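\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{para}[thm]{\hskip -0.6mm}
\newtheorem*{remarkB}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\s}{\mathfrak s}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\df}{def}
\newcommand{\st}[1]{\vskip 2mm\noindent\textit{Step #1.}\hskip 2mm}

\begin{document}

\title{Simply connected smooth $4$-manifolds without involutions}
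\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We construct closed simply connected smooth $4$-manifolds which admit no smooth involution and, more generally, no periodic diffeomorphism of period below a given bound.
\end{abstract}

\maketitle

\section{Introduction}

The most familiar simply connected $4$-manifolds, such as $S^4$, the rational surfaces and the complete intersections, all carry smooth involutions. Raymond and Schultz \cite[p.~260]{BH} asked whether there is a closed simply connected manifold on which no non-trivial finite group acts effectively. As a weaker question, they asked for one with no involution (see the surveys \cite{Puppe,Mundet}). Edmonds \cite{Ed87} showed that every closed simply connected $4$-manifold has locally linear periodic maps of every prime period $p>3$. For smooth actions on $4$-manifolds, both questions have, to our knowledge, remained open.

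\smallskip
In this paper we answer the question about involutions. Let $W_n$ be the connected sum of six $K3$ surfaces and $n$ copies of $S^2\times S^2$.

\begin{thma}
For every odd $n\geq 9$, there are infinitely many pairwise non-diffeomorphic smooth manifolds which are homeomorphic to $W_n$ and admit no smooth involution.
\end{thma}

No assumption is made on the fixed point set of the involution, or on its action in homology. A version for other periods is given in Section~\ref{S.odd} (Theorem~B): for every $N$, there are closed simply connected smooth $4$-manifolds with no periodic diffeomorphism of period at most $N$.

\smallskip
The starting point is the work of Hambleton and Hausmann \cite{HH} on conjugation $4$-manifolds. In the simply connected case, a conjugation is an involution with fixed points which acts as $-1$ on $H^2$. They regard its quotient as a smooth $4$-manifold containing a branch surface, and show that this quotient is a $\Z_2$-homology sphere. They also prove that a simply connected spin conjugation $4$-manifold has signature zero. We apply their approach to an involution which acts as $\pm1$ only on the positive part $H^+$ of the cohomology. If it fixes a surface, then the smooth quotient contradicts either Donaldson's theorem or the adjunction inequality (Proposition~\ref{P.surface}). If its fixed points are isolated, it limits the supply of odd Seiberg--Witten invariants (Proposition~\ref{P.points}). It remains to build manifolds with many odd invariants, on which every periodic diffeomorphism acts as $\pm1$ on $H^+$.

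The plan of first reducing the action in cohomology to $\pm1$ is that of Puppe \cite{Puppe} in dimension $6$. His examples turned out to have conjugations, as shown by Olbermann \cite{Olb} (see also Kreck \cite{Kreck}). In dimension $4$, Matumoto \cite{Mat} and Ruberman \cite{Rub} excluded homologically trivial involutions on simply connected spin manifolds of non-zero signature. The closest earlier work is that of Chen and Kwasik \cite{CK}. They used knot surgery to restrict actions in cohomology, and found exotic $K3$ surfaces on which certain groups of symmetries of the standard one cannot act. We use this idea, together with the mod $p$ vanishing theorem of Fang \cite{Fang}. Our fibre sums are modelled on those of Fintushel and Stern \cite{FS04}.

\begin{remarkB}
The manifolds of Theorem~B depend on $N$. We do not obtain a single manifold which excludes all periods, so the first question of Raymond and Schultz is not settled here.
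\end{remarkB}

Throughout, $X$ is a closed, oriented, simply connected, smooth spin $4$-manifold, and $H=H^2(X;\Z)$ is identified with $H_2(X;\Z)$. The identity does not count as an involution or as a periodic map. We write $G$ for a group of prime order $p$, with generator $\tau$, and put $\zeta=e^{2\pi i/p}$. Actions of $G$ are smooth and non-trivial, and they preserve the orientation. The last condition is automatic when $\sign(X)\neq0$.

\section{Involutions on spin $4$-manifolds}\label{S.inv}

\begin{para}\label{sw}\textbf{Seiberg--Witten invariants}.
Suppose that $b^+=b^+(X)>1$, and put $d=(b^++1)/2$. We write the Seiberg--Witten invariant as an element
$$\SW_X=\sum\SW_X(K)\,e^K\in\Z[H].$$
It is preserved up to sign by orientation-preserving diffeomorphisms, and by the map $K\mapsto-K$, which we denote by a bar. A class $K$ is \emph{basic} if $\SW_X(K)\neq0$. Such a class is characteristic and satisfies $K^2\geq2\chi(X)+3\sign(X)$. Equality means that the Dirac operator has complex index $d$. If equality holds for all basic classes, $X$ has \emph{simple type}.

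Let $K$ be basic, and let $F\subset X$ be a closed connected oriented surface of genus $h$ with $[F]\neq0$. We use two forms of the adjunction inequality.
\begin{enumerate}
\item[(a)] If $F^2\geq0$, then $F^2+|K\cdot F|\leq2h-2$. In particular $h>0$ \cite{KM,MST,FS95}.
\item[(b)] If $X$ has simple type, then $F^2+|K\cdot F|\leq\max(2h-2,0)$, whatever the sign of $F^2$ \cite{FS95,OS}.
\end{enumerate}
\end{para}

\begin{para}\textbf{Weights}.
Let $G$ act on $X$. The fixed set $X^G$ consists of isolated points and orientable surfaces (see \cite{Ed81} for $p=2$). At an isolated fixed point $x$, the map $\tau$ acts on the oriented space $T_xX=\C^2$ by $(\zeta^{a_x},\zeta^{b_x})$. We let $H^+$ be the space of self-dual harmonic forms of an invariant metric.

Since $G$ is cyclic and $X$ is simply connected, the action lifts to every complex line bundle or spin$^c$ structure whose Chern class lies in $H^G$. If $\xi$ is an equivariant line bundle, $\tau$ acts on its fibre at $x\in X^G$ by $\zeta^{w_x(\xi)}$. We call $w_x(\xi)\in\F_p$ the \emph{weight} of $\xi$ at $x$.
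\end{para}

The next lemma collects some standard facts (compare \cite{Ed89}).

\begin{Lemma}\label{L.weights}
Let $G$ act on $X$.
\begin{enumerate}
\item If $X^G$ is disconnected, then $[F]\neq0$ for every $2$-dimensional component $F$.
\item Let $\xi$ and $\xi'$ be equivariant line bundles. If $\xi$ has weight $0$ and degree $0$ on every fixed surface, then
$$c_1(\xi)\cdot c_1(\xi')\equiv\sum_x\frac{w_x(\xi)\,w_x(\xi')}{a_xb_x}\pmod p,$$
where $x$ runs over the isolated fixed points.
\item Let $I\subset H^G$ be a primitive isotropic sublattice, and let $I_0$ consist of the $T\in I$ with $T\cdot H^G\subset p\Z$. Then
$$2\dim_{\F_p}(I_0/pI)\leq\rank H-\rank H^G.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
The class dual to $F$ in $H^2_G(X;\F_p)$ is non-zero at the points of $F$, and zero at the other fixed points. If $[F]=0$, this class comes from $H^2(BG;\F_p)$, because $H^1(X;\F_p)=0$. It then has the same value at all fixed points. This proves (1).

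Part (2) is the localization formula \cite{AP} for the product of the two equivariant Chern classes. The surfaces do not contribute, since the equivariant class of $\xi$ vanishes on them.

For (3), let $A=(H^G)^*/H^G$ be the discriminant group, with its non-singular form. As $H$ is unimodular, $A$ is isomorphic to the discriminant group of the orthogonal complement of $H^G$. It is therefore generated by $\rank H-\rank H^G$ elements. Also $(H^G)^*$ is the image of $H$ under averaging over $G$, so $pA=0$. The map $T\mapsto T/p$ embeds $I_0/pI$ in $A$ as an isotropic subspace, and the inequality follows.
\end{proof}

For an equivariant spin$^c$ structure, let $d_j$ denote the multiplicity of the character $\tau\mapsto\zeta^j$ in the index of the Dirac operator. The first assertion below is Fang's theorem \cite{Fang} (see also \cite{Nak}). Both assertions are proved in the Appendix.

\begin{Proposition}\label{P.window}
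Suppose that $b^+>1$ and that $G$ acts trivially on $H^+$. Let $\s$ be an equivariant spin$^c$ structure of index $d$, with $\SW_X(c_1(\s))\not\equiv0\pmod p$. Then $d_j\geq d$ for some $j$. If $p$ is odd and does not divide $d-1$, then $d\leq d_j\leq d+p-2$ for some $j$.
\end{Proposition}

\begin{para}\textbf{Quotients of involutions}.
Now let $p=2$. The involution $\tau$ lifts to a map $\hat\tau$ of the spin structure. By \cite[Prop.~8.46]{AB}, either $X^G$ is finite, or it is a non-empty surface and $\hat\tau^2=-1$. In the second case, $M=X/G$ is a closed smooth $4$-manifold, and $X\to M$ is a $2$-fold branched covering \cite[\S7]{HH}.
\end{para}

Part (1) of the next result extends the vanishing of the signature in \cite[\S2]{HH}, which corresponds to $b_2(M)=0$. For related inequalities, see Bryan \cite{Bryan}.

\begin{Proposition}\label{P.surface}
Let $\tau$ be an involution of $X$ whose fixed set is a non-empty surface, and let $M=X/G$.
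\begin{enumerate}
\item If $\sign(X)<0$, then $b^+(M)>0$.
\item If $b^+(X)>1$ and $\SW_X\neq0$, then $b^+(M)\leq b^+(X)/2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $F=\bigcup F_i$ be the fixed set and $B=\bigcup B_i$ its image in $M$, so that $B_i^2=2F_i^2$. As in \cite{HH}, the Euler characteristic and the $G$-signature theorem \cite{AS} give
\begin{equation}\label{E.quot}
2\chi(M)=\chi(X)+\chi(F),\qquad 2\sign(M)=\sign(X)+F^2 .
\end{equation}

We claim that $M$ has a characteristic class $c$ with $c^2=F^2/2$. The map $i\hat\tau$ is an involution of the spin$^c$ structure associated with the spin structure, and it acts by $-1$ on the trivial determinant line. We thus get a spin$^c$ structure $\s_0$ on $M-B$ with determinant $\lambda\otimes\C$, where $\lambda$ is the real line bundle of the covering. It differs from the restriction of a spin$^c$ structure on $M$ by a class $u\in H^2(M-B;\Z)$. The class $2u$ extends over $M$ up to torsion, and $H^3(M,M-B;\Z)\cong H^1(B;\Z)$ is torsion free. Hence $u$ extends over $M$, and so does $\s_0$.

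Let $c$ be the Chern class of an extension. The square of the determinant line has a canonical trivialization over $M-B$. Therefore $2c=\sum k_i[B_i]$, where $k_i$ is the winding number of this trivialization on a meridian of $B_i$. Each $k_i$ is odd, because $\lambda$ is non-trivial on the meridian. Twisting by the line bundle dual to $B_i$ changes $k_i$ by $4$, so we may arrange that $k_i=\pm1$. Then $c^2=\frac14\sum B_i^2=F^2/2$, as claimed.

If $b^+(M)=0$, the intersection form of $M$ is diagonal by Donaldson's theorem \cite{Don}, so $c^2\leq\sign(M)$. By \eqref{E.quot}, $\sign(X)=2(\sign(M)-c^2)\geq0$. This proves (1).

For (2), note that $\chi(F_i)+F_i^2\leq0$ whenever $[F_i]\neq0$. This follows from \ref{sw}(a) if $F_i^2\geq0$. Otherwise $F_i^2\leq-2$, since $X$ is spin. By Lemma~\ref{L.weights}(1), a component with $[F_i]=0$ is the whole of $F$. In all cases $\chi(F)+F^2\leq2$. Adding the two equations \eqref{E.quot}, and using $b_1(M)=0$, we obtain $4+4b^+(M)\leq4+2b^+(X)$.
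\end{proof}

\begin{definition}\label{D.mark}
Let $X$ have simple type, with $b^+>1$. A \emph{marking} of $X$ is a pair $(I,\kappa)$, where $I\subset H$ is a primitive isotropic sublattice of rank $b^+-1$, and $\kappa\in I^\perp$ has positive square. Put $J=\Z\kappa\oplus I$. We say that the marked manifold $X$ is
\begin{itemize}
\item \emph{rigid}, if every periodic diffeomorphism acts on $J$ as $+1$ or as $-1$;
\item \emph{$p$-full}, if there is a class $K\in J$ with $\SW_X(K)\not\equiv0\pmod p$, such that every coset of $pI$ in $I$ contains a class $T$ with $\SW_X(K+2T)\not\equiv0\pmod p$.
\end{itemize}
\end{definition}

The lattice $J^\perp$ is negative semi-definite. If $\tau$ acts on $J$ by a sign, the other isotypic components of $H\otimes\R$ are non-degenerate and orthogonal to $J$, hence negative definite. Thus $\tau$ acts on $H^+$ by the same sign.

\begin{Proposition}\label{P.points}
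Let $X$ be marked and $2$-full. If $X$ has an involution with finite (possibly empty) fixed set which acts on $J$ by a sign, then $4\rank I\leq|\sign(X)|$.
\end{Proposition}

\begin{proof}
Let $\epsilon$ be the sign. The $G$-signature vanishes, so $\tau$ has the same trace $\epsilon b^+$ on $H^+$ and on its orthogonal complement. By the Lefschetz formula there are $2+2\epsilon b^+$ fixed points. Hence $\epsilon=1$, there are $4d$ fixed points, and $\rank H-\rank H^G=|\sign(X)|/2$.

For an equivariant spin$^c$ structure of index $d$, the index theorem gives
$$d_0+d_1=d,\qquad d_0-d_1=\tfrac14\sum_x\epsilon_x,\qquad\epsilon_x=\pm1 .$$
If its Seiberg--Witten invariant is odd, then $|d_0-d_1|\geq d$ by Proposition~\ref{P.window}. The $4d$ signs $\epsilon_x$ are then all equal.

Apply this to the classes $K$ and $K+2T$ of Definition~\ref{D.mark}. Twisting by an equivariant line bundle $\xi$ with $c_1(\xi)=T$ multiplies $\epsilon_x$ by $(-1)^{w_x(\xi)}$. The weights of $\xi$ are therefore all equal, and we may choose the lift so that they vanish. By Lemma~\ref{L.weights}(2), $T\in I_0$. These classes $T$ represent all of $I/2I$, so $I_0=I$. Now use Lemma~\ref{L.weights}(3).
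\end{proof}

\begin{Corollary}\label{C.crit}
Let $X$ be marked, rigid and $2$-full, with $0<-\sign(X)<4(b^+-1)$. Then $X$ has no smooth involution.
\end{Corollary}

\begin{proof}
An involution would act on $J$, and so on $H^+$, by a sign. Thus $b^+(X/G)$ would be $0$ or $b^+(X)$. By Proposition~\ref{P.surface} the fixed set is not a surface, and by Proposition~\ref{P.points} it is not finite.
\end{proof}

\section{The proof of Theorem A}\label{S.proof}

Fix $g\geq3$. We construct the manifolds in three stages: a link surgery $Z$, a fibre sum $X_0$ of two copies of $Z$, and a sequence of knot surgeries on $X_0$.

\begin{para}\textbf{The link surgery}.
Let $L_1\cup L_2\cup L_3$ be the alternating chain link $6^3_1$. For suitable orientations, its Alexander polynomial is $xy+yz+zx-x-y-z$ \cite[Appendix~C]{Rolfsen}. The component $L_1$ bounds a disk which meets each of $L_2$ and $L_3$ once. Add small meridian circles $L_4,L_5,L_6$ of $L_1,L_2,L_3$, and tie the $(2,2g-3)$ torus knot into $L_1$. The resulting link $L$ has Alexander polynomial
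$$\Delta_L=\Delta(x)\,(x-1)(y-1)(z-1)(xy+yz+zx-x-y-z),$$
where $\Delta$ is monic of degree $2g-4$. As a polynomial in $x$, it has degree $2g-2$ and leading coefficient
\begin{equation}\label{E.Q}
Q(y,z)=(y-1)(z-1)(y+z-1).
\end{equation}
Let $Y$ be the exterior of $L$, with meridians $m_i$ and preferred longitudes $\ell_i$ on the boundary tori $\partial_iY$. It contains a connected non-separating surface $D$ of genus $g-2$, with boundary $\ell_1\cup m_2\cup m_3\cup m_4$.

Let $E$ be the exterior of a regular fibre in the rational elliptic surface. It is simply connected, and $\partial E=\alpha\times\beta\times\mu$ is a product of three circles. The meridian $\mu$ bounds a punctured section, and each of $\alpha$ and $\beta$ has six parallel copies bounding vanishing disks. These thirteen disks are disjoint. Each has self-intersection $-1$ relative to the product framing of $\partial E$ (see \cite[Chapter~8]{GS}).

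Form $Z$ by gluing six copies of $E$ to $S^1\times Y$, matching $\alpha,\beta,\mu$ with $S^1,m_i,\ell_i$. Then $Z$ is simply connected, $\chi(Z)=72$ and $\sign(Z)=-48$. Put
$$A_i=[S^1\times m_i],\qquad B_i=[m_i\times\ell_i].$$
Every orientation-preserving diffeomorphism of $\partial E$ extends over $E$ \cite[Theorem~8.3.11]{GS}, so $Z$ is the link surgery manifold of Fintushel and Stern. By \cite[\S3]{FS98}, its invariant is the symmetrized Alexander polynomial:
\begin{equation}\label{E.SWZ}
\SW_Z=\pm\,\Delta_L/(x^{g-1}yz),\qquad x=e^{2A_1},\ y=e^{2A_2},\ z=e^{2A_3}.
\end{equation}
The basic classes are characteristic and divisible by $2$, so $Z$ is spin.

Cap off $\{1\}\times D$ with the punctured section along $\ell_1$, and with vanishing disks along $m_2,m_3,m_4$. This gives a closed surface of genus $g-2$ and square $-4$. Choose parallel copies $c_0,c_1,c_2$ of $m_1$ inside $Y$, each meeting $D$ once. Add the tori $S^1\times c_1$ and $S^1\times c_2$ to the capped surface, oriented so that the two double points are positive, and smooth these points. The result is a surface $\Sigma\subset Z$ of genus $g$, with $\Sigma^2=0$ and $\Sigma\cdot A_1=1$.
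\end{para}

\begin{para}\textbf{The fibre sum}.
Let $Z^\circ$ be the complement of an open tubular neighbourhood of $\Sigma$, with boundary $\Sigma\times S^1$. Let $X_0$ be the union of two copies of $Z^\circ$, glued by the identity of $\Sigma$ and a reflection of $S^1$. We insert a neck $\Sigma\times S^1\times[0,1]$ between them. The gluing map extends over $\Sigma\times D^2$ and preserves the spin structure there, so $X_0$ is spin. We have
$$\chi(X_0)=140+4g,\qquad\sign(X_0)=-96 .$$
The two punctured copies of $S^1\times c_0$ form a surface $\Sigma'$ of genus $2$, with $(\Sigma')^2=0$ and $\Sigma\cdot\Sigma'=1$. Put
$$\kappa=2[\Sigma]+(2g-2)[\Sigma'],\qquad\text{so that}\qquad\kappa^2=8(g-1)=2\chi(X_0)+3\sign(X_0).$$
A curve $\gamma\subset\Sigma$ gives a \emph{rim torus} $\gamma\times S^1$ in the neck. Let $R\subset H_2(X_0;\Z)$ be the span of the rim tori.
\end{para}

\begin{Lemma}\label{L.tori}
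The manifold $X_0$ is simply connected, with $b^+=2g+21$. It contains disjoint tori $T_1,\dots,T_l$, each primitive and of square zero, with the following properties.
\begin{enumerate}
\item They span a primitive isotropic lattice $I\supset R$ of rank $b^+-1$, orthogonal to $\Sigma$ and $\Sigma'$.
\item An automorphism of $I$ which sends each $T_i$ to $\pm T_i$ is equal to $\pm1$.
\item Each $T_i$ contains an essential simple closed curve with a push-off that is null-homotopic in $X_0-\bigcup T_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $e\subset Y$ be a small meridian circle of $c_1$, away from $D$. Then $S^1\times e$ is the rim torus of a non-separating curve on $\Sigma$. Extend this curve to a basis of $H_1(\Sigma;\Z)$, and let $\rho_1,\dots,\rho_{2g}$ be the corresponding rim classes. We take three families of tori, the first two in each copy of $Z^\circ$.
\begin{itemize}
\item[(i)] For $2\leq i\leq6$, we take tori in the classes $A_i$, $B_i$ and $A_i+B_i$, at different levels of a thin collar of $S^1\times\partial_iY$. Each is the product of $m_i$ with a curve in $S^1\times\ell_i$. The surface $\Sigma$ meets a level in at most one copy of $m_i$, so it can be avoided.
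\item[(ii)] For $2\leq i\leq6$, we take the product of $S^1$ with a band sum of copies of $m_i$ and $e$. Its class is $A_i\pm\rho_1$. The band sums are chosen disjointly, away from the collars, in the connected manifold $Y-(D\cup c_0\cup c_1\cup c_2)$.
\item[(iii)] We take rim tori in the classes $\rho_j$, and $\rho_1+\rho_j$ for $j>1$. They lie at different levels of the neck and avoid $\Sigma'$.
\end{itemize}

We begin with (3). In family (i), a push-off of $m_i$ moves across the collar, missing the other tori. It then bounds a vanishing disk different from the one used in $\Sigma$. In family (ii), a push-off of the $S^1$ factor moves to $S^1\times\partial_1Y$, where it bounds a vanishing disk disjoint from the section. In family (iii), we use the meridian of $\Sigma$, which moves to the end of the neck. There it bounds the punctured torus $S^1\times c_0$, so it is a commutator of $c_0$ and the $S^1$ factor. The $S^1$ factor is null-homotopic as in (ii). This proves (3). It also shows that $Z^\circ$ and $X_0$ are simply connected, and the value of $b^+$ follows.

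For (1), it suffices to show that the $2g$ classes $\rho_j$ and the twenty classes $A_i,B_i$ ($i\geq2$) from the two halves are independent over every field. Since $H^1(E)=0$, the group $H_2(S^1\times Y)$ injects into $H_2(Z)$. So the ten classes from one half are independent in $H_2(Z)$. They remain independent modulo $[\Sigma]$, since they are orthogonal to $A_1$. By the Mayer--Vietoris sequence, a relation in $X_0$ can therefore involve only the $\rho_j$. But $H_2(\Sigma\times S^1)$ injects into $H_2(X_0)$, since $H^1(Z^\circ)=0$.

Finally, if $T$, $T'$ and $T\pm T'$ are eigenvectors, with $T$ and $T'$ independent, then their eigenvalues agree. Our families connect every basis element to $\rho_1$ in this way, which gives (2).
\end{proof}

\begin{Lemma}\label{L.SW}
We have $\SW_{X_0}=e^\kappa P\pm e^{-\kappa}\bar P$, where $P\in\Z[I]$. The coefficients of $P$ have greatest common divisor $1$, and $\bar P\neq\pm e^vP$ for all $v\in I$.
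\end{Lemma}

\begin{proof}
Write a basic class as $K=a[\Sigma]+b[\Sigma']+v$, with $v$ orthogonal to $\Sigma$ and $\Sigma'$. By \ref{sw}(a), we have $|a|\leq2$, $|b|\leq2g-2$ and $v\in I^\perp$. The orthogonal complement of $\Sigma$, $\Sigma'$ and $I$ is negative semi-definite, with radical $I$. Hence
$$8(g-1)\leq K^2=2ab+v^2\leq8(g-1),$$
and $K\in\pm\kappa+I$. This gives the form of $\SW_{X_0}$.

We now use the product formula of Morgan, Szab\'o and Taubes \cite[Theorem~3.1]{MST}. Let $K$ be characteristic, with $K\cdot\Sigma=2g-2$ and $K\cdot R=0$. The formula reads
$$\sum\SW_{X_0}(K')=\pm\sum\SW_Z(K_1)\SW_Z(K_2).$$
Here $K'$ runs over the characteristic classes with the same square as $K$ and the same restrictions to the two halves. The pair $(K_1,K_2)$ runs over the characteristic extensions of these restrictions to $Z$ with $K_1^2+K_2^2=K^2-8(g-1)$.

Take $K\in\kappa+u_1+u_2+R$, where $u_1$ and $u_2$ are combinations of the $A_i,B_i$ ($i\geq2$) in the two halves. Classes with the same restrictions differ by an element of $\Z[\Sigma]\oplus R$, and the condition on the square leaves only $K'\in K+R$. The extensions to $Z$ are the classes $(2g-2)A_1+u_j$, plus multiples of $[\Sigma]$. These multiples vanish for basic classes, which are orthogonal to $A_1$.

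By \eqref{E.SWZ}, the image of $P$ in $\Z[I/R]$ therefore has the same coefficients, up to signs, as a monomial times $Q(y,z)Q(y',z')$. The primed variables belong to the second half. By \eqref{E.Q}, the Newton polygon of $Q$ is the pentagon with vertices
$$(0,0),\quad(2,0),\quad(2,1),\quad(1,2),\quad(0,2),$$
and the coefficients at the vertices are $\pm1$. Thus the image of $P$ has a coefficient $\pm1$, and its support is not centrally symmetric. Both assertions about $P$ follow.
\end{proof}

\begin{para}\label{knots}\textbf{The knot surgeries}.
For an odd prime $q$, put
$$\Delta_q(t)=\pm\sum_{|j|\leq(q-1)/2}(-1)^j\,t^{qj},$$
with the sign chosen so that $\Delta_q(1)=1$. This is the Alexander polynomial of a knot \cite{Rolfsen}. Up to a unit, $\Delta_q(t^2)$ is the cyclotomic polynomial $\Phi_{4q^2}(t)$.

Fix a norm on $H_2(X_0;\R)$ in which non-zero integral classes have length at least $1$. Choose odd primes $q_1<\dots<q_l$ successively, so that $q_i$ exceeds the diameter of the support of $\SW_{X_0}\prod_{j<i}\Delta_{q_j}(e^{2T_j})$.

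Replace a tubular neighbourhood of each $T_i$ by the product of $S^1$ with the exterior of a knot with polynomial $\Delta_{q_i}$. The longitude of the knot is glued to the meridian of $T_i$, and the meridian of the knot to the push-off of Lemma~\ref{L.tori}(3). Call the result $X$. Collapsing the knot exteriors to solid tori identifies the homology and intersection form of $X$ with those of $X_0$. The knot surgery formula \cite{FS98} gives
\begin{equation}\label{E.SWX}
\SW_X=\SW_{X_0}\cdot\prod_i\Delta_{q_i}(e^{2T_i}).
\end{equation}
By \cite{MT} and \cite[Theorem~1.1]{Taubes}, this formula holds for all tori of square zero which are non-zero in real homology.
\end{para}

\begin{Lemma}\label{L.X}
The manifold $X$ is homeomorphic to $W_{2g+3}$ and has simple type. With the marking $(I,\kappa)$, it is rigid, and it is $p$-full for every prime $p<q_1$.
\end{Lemma}

\begin{proof}
The meridian of each knot is null-homotopic in $X$. So the knot groups die in $\pi_1(X)$, and with them the meridians of the $T_i$. By Van Kampen's theorem, $\pi_1(X)$ is a quotient of $\pi_1(X_0)=1$. The intersection form is even, with signature $-96$ and $b^+=2g+21$. Freedman's theorem \cite{Freedman} now gives the homeomorphism type. All basic classes lie in $\pm\kappa+I$, so $X$ has simple type.

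By the choice of the $q_i$, no two terms in the expansion of \eqref{E.SWX} have the same exponent. For a basic class $K$ of $X_0$ we therefore have
\begin{equation}\label{E.box}
\SW_X\Big(K+2\sum j_iq_iT_i\Big)=\pm\SW_{X_0}(K),\qquad|j_i|\leq(q_i-1)/2 .
\end{equation}
By Lemma~\ref{L.SW}, we may choose $K$ so that this number is prime to $p$. If $p<q_1$, each $j_iq_i$ runs through all residues mod $p$. Hence $X$ is $p$-full.

Let $\phi$ be the automorphism of $H$ induced by a periodic diffeomorphism. The ring $\Z[H]$ has unique factorization, and $\Delta_{q_i}(e^{2T_i})$ is irreducible because $T_i$ is primitive. Its image under $\phi$ is again an irreducible factor of $\SW_X$. The Newton polytope of this image is a segment of lattice length $2q_i(q_i-1)$. This is too long for a factor of $\SW_{X_0}$, and it determines $i$. Hence $\phi(T_i)=\pm T_i$. By Lemma~\ref{L.tori}(2), $\phi$ acts on $I$ by a sign $\epsilon$.

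The map $\epsilon\phi$ is the identity on $I$, and it preserves $\SW_X$ up to sign. By \eqref{E.SWX}, it also preserves $\SW_{X_0}$ up to sign. Thus $\epsilon\phi(\kappa)=\pm\kappa+v$ for some $v\in I$. The minus sign would give $\bar P=\pm e^vP$, contrary to Lemma~\ref{L.SW}. So $\epsilon\phi(\kappa)=\kappa+v$, and $v=0$ since $\phi$ has finite order. Therefore $\phi=\epsilon$ on $J$.
\end{proof}

\begin{proof}[The proof of Theorem A]
Write $n=2g+3$, with $g\geq3$. The manifolds $X$ of Lemma~\ref{L.X} are rigid and $2$-full, and
$$-\sign(X)=96<8g+80=4(b^+-1).$$
By Corollary~\ref{C.crit}, they have no smooth involution. By \eqref{E.box}, the number of basic classes of $X$ is $q_1\cdots q_l$ times that of $X_0$. Varying the primes gives infinitely many diffeomorphism types.
\end{proof}

\section{Examples and Remarks}

\begin{example}
For $n$ odd, $W_n$ itself has smooth involutions. Start with an orientation-preserving involution of $S^2\times S^2$, and attach half of the remaining summands at each point of a free orbit. Thus the manifolds of Theorem~A do have locally linear involutions. The smallest of them have $b^+=27$ and $b_2=150$.
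\end{example}

\begin{Corollary}
Let $X$ be one of the manifolds of Theorem~A. Then $X$ is not a $2$-fold covering of a smooth $4$-manifold, either unbranched or branched along a smooth surface. For every Riemannian metric on $X$, the isometry group is finite of odd order.
\end{Corollary}

\begin{proof}
Such a covering has a smooth covering involution \cite[\S7]{HH}. The isometry group is a compact Lie group with no element of order $2$.
\end{proof}

\begin{example}
A real structure on the $K3$ surface with non-empty real part has $b^+(X/G)=1$. This is the only value allowed by Proposition~\ref{P.surface}. On the other hand, if $2\chi(X)+3\sign(X)=0$, then $|\sign(X)|=4(b^++1)$, and the inequality of Proposition~\ref{P.points} holds for every isotropic lattice. This is why we need a fibre sum along a surface of higher genus.
\end{example}

\begin{remark}
If $P$ were symmetric, the invariant $\SW_X$ would allow an involution acting as $+1$ on $\kappa$ and as $-1$ on $I$. Its quotient would have $b^+=1$, which Proposition~\ref{P.surface} does not exclude. Knot surgery cannot remove this possibility, because Alexander polynomials are symmetric. The leading coefficient of a multivariable Alexander polynomial need not be symmetric, and the chain link is used for this reason. Compare the sutured torsions computed in \cite{FJR}.
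\end{remark}

\section{Periodic maps of odd order}\label{S.odd}

For large $g$, the same manifolds also exclude the small odd periods.

\begin{thmb}
For every $N$ there is an integer $n_0$ with the following property. Let $n\geq n_0$ be odd, and suppose that $n+17$ has no odd prime factor $p\leq N$. Then there are infinitely many pairwise non-diffeomorphic smooth manifolds which are homeomorphic to $W_n$ and admit no non-trivial smooth action of $\Z_p$ for any prime $p\leq N$.
\end{thmb}

There is a new difficulty for odd $p$. Isolated fixed points and fixed surfaces can occur together, and a surface of very negative square can make some $d_j$ large. We shall therefore need both bounds of Proposition~\ref{P.window}, and the following combinatorial lemma.

\begin{Lemma}\label{L.sums}
Let $p$ be an odd prime, $k\geq2$ and $c>0$. There is a $\delta>0$ such that the following holds for all sufficiently large $a$. Let $S$ be a set of at most $ca$ vectors in an $\F_p$-vector space, containing a linearly independent subset $\Omega$ with $a$ elements. Suppose that no non-zero vector is a difference of two elements of $S$ in more than $\delta a$ ways. Then some sum of $k$ distinct elements of $\Omega$ has no other expression, up to order, as a sum of $k$ elements of $S$.
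\end{Lemma}

\begin{proof}
Suppose that the conclusion fails. In this proof, $\gg$ denotes an inequality up to a positive factor depending only on $k$ and $c$. For a $k$-element subset $U\subset\Omega$, let $s(U)$ be its sum. A second expression for $s(U)$ must use a vector outside $\Omega$, by linear independence. So we can write
$$s(U)=y(U)+v(U),$$
where $y(U)\in S-\Omega$ and $v(U)$ is a sum of $k-1$ elements of $S$. The function $v$ takes at most $(ca)^{k-1}$ values, and $U$ is determined by $y(U)$ and $v(U)$.

By the Cauchy--Schwarz inequality, there are $\gg a^{k+1}$ pairs $(U,U')$ with $v(U)=v(U')$. Fix a value $y'$ of $y(U')$ which occurs for $\gg a^k$ of these pairs, and keep only those. Now $U'$ is determined by $v(U)$, and
$$y(U)-y'=s(U)-s(U').$$
Since $p$ is odd, this equation shows that $y(U)$ determines the set $U-U'$. Hence at most $ca\cdot a^{k-2}$ of the pairs have $|U-U'|\geq2$. At most $(ca)^{k-1}$ have $U=U'$. This leaves $\gg a^k$ pairs with $U-U'=\{\omega\}$ and $U'-U=\{\omega'\}$.

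Among these, $\gg a$ pairs have the same $v(U)$, hence the same $U'$, and also the same $\omega'$. Their elements $\omega$ are distinct, and
$$y(U)-\omega=y'-\omega'\neq0 .$$
This contradicts the hypothesis if $\delta$ is small enough.
\end{proof}

For odd $p$, summing the $G$-signature formula \cite{AS} over the non-trivial elements of $G$ gives
\begin{equation}\label{E.Gsign}
\sum_{t=1}^{p-1}\sign(\tau^t,X)=\sum_x\df(x)+\frac{p^2-1}3\sum_FF^2 .
\end{equation}
Here $F$ runs over the connected fixed surfaces, $x$ runs over the isolated fixed points, and
$$\df(x)=-\sum_{t=1}^{p-1}\cot\frac{\pi ta_x}p\,\cot\frac{\pi tb_x}p .$$

\begin{Proposition}\label{P.odd}
Let $p$ be an odd prime. Let $X$ be marked and $p$-full, with $\sign(X)=-96$. Suppose that $d$ is sufficiently large in terms of $p$, and that $p$ does not divide $d-1$. Then $G$ has no action on $X$ which is trivial on $J$ and whose fixed surfaces are all orthogonal to $I$.
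\end{Proposition}

\begin{proof}
Suppose that there is such an action. The constants in $O(\ )$ depend only on $p$.

\st{1. The fixed set} The lattice $I^\perp/I$ has rank $98$. The orthogonal complement of $H^G$ injects into it, so $\rank H-\rank H^G\leq98$. It follows that $\sign(\tau^t,X)=O(1)$ and $\chi(X^G)=\chi(X)+O(1)$. By the Smith inequality \cite{AP}, the total Betti number of $X^G$ is at most $\chi(X)$. The fixed surfaces therefore have total genus $O(1)$, and $X^G$ is disconnected.

A fixed sphere has negative square, by Lemma~\ref{L.weights}(1) and \ref{sw}(a). Being disjoint, the fixed spheres are then independent in $I^\perp/I$. So there are $O(1)$ fixed surfaces, and the number of isolated fixed points is
$$f=2\rank I+O(1)=4d+O(1).$$

\st{2. The space of weights} Consider the equivariant line bundles $\xi$ with $c_1(\xi)\in I$ and with weight $0$ on all fixed surfaces. Their weights at the isolated points form a subspace $C\subset\F_p^f$. By Lemma~\ref{L.weights}(2), $C$ is isotropic for the non-degenerate form
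$$\langle w,w'\rangle=\sum_xw_xw'_x/(a_xb_x).$$
The same formula shows that $c_1(\xi)\in I_0$ if all the weights of $\xi$ vanish. The surfaces impose $O(1)$ linear conditions, so Lemma~\ref{L.weights}(3) gives $\dim C\geq f/2-O(1)$.

Let $K$ be as in Definition~\ref{D.mark}, and let $\s$ be an equivariant spin$^c$ structure with $c_1(\s)=K$. For $\xi$ as above, $\s\otimes\xi$ has index $d$, and $\xi$ is equivariantly trivial on the fixed surfaces. By the equivariant index theorem \cite{AS}, the multiplicities $d_j$ for $\s\otimes\xi$ depend only on the weight vector $w\in C$, and
\begin{equation}\label{E.dj}
d_j(w)=c_j+\frac1p\sum_x\sum_{t=1}^{p-1}\nu_x(t)\,\zeta^{t(w_x-j)},\qquad
\nu_x(t)=\frac{\zeta^{te_x}}{(1-\zeta^{ta_x})(1-\zeta^{tb_x})}.
\end{equation}
The residues $e_x$ and the constants $c_j$ do not depend on $w$. The contribution of a fixed surface $F$ is linear in $F^2$ and $K\cdot F$, with coefficients $O(1)$. By \ref{sw}(b) and Step~1, we have $F^2+|K\cdot F|\leq O(1)$. Together with \eqref{E.Gsign}, this gives
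\begin{equation}\label{E.cj}
c_j=\frac dp+O\Big(1+\Big|\sum_FF^2\Big|\Big)=\frac dp+O\Big(1+\Big|\sum_x\df(x)\Big|\Big).
\end{equation}

Tensoring $\xi$ with a $p$-th power does not change its weights. Since $X$ is $p$-full, every $w\in C$ therefore comes from a bundle $\xi$ with $\SW_X(K+2c_1(\xi))\not\equiv0\pmod p$. Proposition~\ref{P.window} now yields
\begin{equation}\label{E.prod}
\prod_{j=0}^{p-1}\ \prod_{i=0}^{p-2}\big(d_j(w)-d-i\big)=0\qquad\text{for all }w\in C.
\end{equation}
We shall contradict this by finding a non-zero Fourier coefficient of the product on a suitable subspace of $C$.

\st{3. Blocks} Let $C'\subset C$ be a subspace of codimension at most $m$. The constants in $O_m(\ )$ may depend on $m$ as well as on $p$. Let $\lambda_x$ be the linear form $w\mapsto w_x$ on $C'$. For a set $U$ of isolated fixed points, the common kernel of the $\lambda_x$ with $x\in U$ is an isotropic subspace of $\F_p^{f-|U|}$. Hence
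\begin{equation}\label{E.rank}
\dim\operatorname{span}\{\lambda_x\mid x\in U\}\geq|U|/2-O_m(1).
\end{equation}

Divide the points with $\lambda_x\neq0$ into \emph{blocks}, two points being in the same block if their forms are proportional. The projection of $C'$ to the coordinates of a block is a line. These lines are mutually orthogonal, and their sum contains $C'$. Call a block \emph{null} if its line is isotropic. A null block has at least two points. If there are $f_0$ null blocks and $f_1$ others, then
$$f\geq2f_0+f_1\geq2\dim C'\geq f-O_m(1).$$
Thus all but $O_m(1)$ of the points lie in blocks with one point, or in null blocks with two points. We call these blocks \emph{regular}.

Expand each $d_j$ in the characters $\zeta^\lambda$ of $C'$, where $\lambda$ runs over the linear forms. Call a regular block containing $x$ \emph{active} if there is a non-zero multiple $\lambda$ of $\lambda_x$ such that $\zeta^\lambda$ has non-zero coefficient in every $d_j$. By \eqref{E.dj}, a block with one point is active.

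For a null block $\{x,y\}$ with $\lambda_y=u\lambda_x$, the coefficient of $\zeta^{t\lambda_y}$ in $pd_j$ is
$$\nu_x(ut)\,\zeta^{-utj}+\nu_y(t)\,\zeta^{-tj}.$$
If the block is not active, then $|\nu_x(ut)|=|\nu_y(t)|$ for all $t\neq0$. The Franz independence lemma \cite[(30.1)]{Cohen} then shows that $(a_y,b_y)=(\pm ua_x,\pm ub_x)$, up to order. Since the block is null, $a_yb_y=-u^2a_xb_x$, so the two signs are opposite. Therefore $\df(x)+\df(y)=0$.

\st{4. Many blocks are active} Let $h$ be the number of active blocks. By Step~3 and \eqref{E.cj},
$$c_j=d/p+O(h)+O_m(1).$$
The function $d_j-c_j$ has $O(f)$ non-zero Fourier coefficients on $C'$, each of size $O_m(1)$. By Parseval's identity, the mean of $\sum_j|d_j-c_j|^2$ is $O_m(f)$. Choose $w\in C'$ at which this sum is at most its mean. By \eqref{E.prod}, some $d_j(w)$ is at least $d$, so
$$d\leq d/p+O(h)+O_m(\sqrt f\,).$$
Hence $h\geq\gamma f$ when $f$ is large in terms of $p$ and $m$, where $\gamma>0$ depends only on $p$.

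For each active block, choose a form $\lambda$ as in the definition. By \eqref{E.dj}, the list of its coefficients in $d_0,\dots,d_{p-1}$ takes one of $O(1)$ values. Keep the most frequent list, and apply \eqref{E.rank}. We obtain a linearly independent set $\Omega$ of at least $\gamma'f$ forms, and numbers $\theta_j\neq0$, such that $\zeta^\lambda$ has coefficient $\theta_j$ in $d_j$ for all $\lambda\in\Omega$. The constant $\gamma'>0$ also depends only on $p$, and not on $m$.

\st{5. The choice of $C'$} Let $k=p(p-1)$ and $c=p/\gamma'$, and take $\delta$ from Lemma~\ref{L.sums}. For a subspace $C'$, let $S$ be the set of all multiples of the forms $\lambda_x$, including $0$. Then $|S|\leq pf$.

Start with $C'=C$. If some $\lambda\neq0$ is a difference of two elements of $S$ in more than $\delta\gamma'f$ ways, replace $C'$ by $\ker\lambda$. This identifies the elements of $S$ which differ by $\lambda$, so $|S|$ drops by at least $\delta\gamma'f/2$. The process stops after at most $m=2p/(\delta\gamma')$ steps, a bound which depends only on $p$.

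For the final subspace $C'$, Step~4 provides $\Omega\subset S$, and Lemma~\ref{L.sums} applies. It gives distinct $\omega_1,\dots,\omega_k\in\Omega$ whose sum has no other expression as a sum of $k$ elements of $S$. Each of the $k$ factors in \eqref{E.prod} is a combination of the characters $\zeta^\lambda$ with $\lambda\in S$. The coefficient of $\zeta^{\omega_1+\dots+\omega_k}$ in their product is therefore the complex number
$$k!\,\prod_j\theta_j^{\,p-1}\neq0 .$$
This contradicts \eqref{E.prod}.
\end{proof}

\begin{proof}[The proof of Theorem B]
Write $n=2g+3$, and let $X$ be as in \ref{knots}, with $q_1>N$. Then $d=g+11$ and $2(d-1)=n+17$. We take $n_0\geq9$ so large that Proposition~\ref{P.odd} applies to every odd prime $p\leq N$. Involutions were excluded in Section~\ref{S.proof}.

Let $G$ act on $X$, with $p\leq N$ odd. The action on $J$ is trivial, since $X$ is rigid. It remains to arrange that the fixed surfaces are orthogonal to $I$.

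The Smith inequality bounds the number of components of $X^G$, and their genera, in terms of $g$. By \ref{sw}(b), the squares of the fixed surfaces are then bounded above. By \eqref{E.Gsign}, they are also bounded below. Applying \ref{sw}(b) again, we find a constant $b$, depending only on $g$ and $N$, such that $|K\cdot F|\leq b$ for every basic class $K$ and every fixed surface $F$.

By \eqref{E.box}, there are basic classes which differ by $2q_iT_i$, so $q_i|T_i\cdot F|\leq b$. If we choose $q_1>b$, then $T_i\cdot F=0$ for all $i$. Proposition~\ref{P.odd} now shows that the action does not exist. As before, varying the $q_i$ gives infinitely many diffeomorphism types.
\end{proof}

\begin{remark}
The proof needs $p$ to be small compared with $b_2(X)$. It gives no information on homologically trivial actions of very large prime order. The problem of bounding such orders is discussed by Chen \cite{Chen}.
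\end{remark}

\section{Appendix: The equivariant monopole map}

We prove Proposition~\ref{P.window}. The first two steps are the localization argument underlying the mod $p$ vanishing theorem (see \cite{Fang,Nak,Baraglia}). The third step applies to the fixed part of the monopole map a known method for bounding the dimension of moduli spaces (compare \cite{BF,KKNY}). Cohomology has coefficients in $\F_p$.

\begin{proof}[The proof of Proposition~\ref{P.window}]
Let $\Gamma=S^1\times G$. Finite dimensional approximation of the Seiberg--Witten equations \cite{BF,Szymik} gives a pointed $\Gamma$-map of representation spheres
$$\Psi\colon S^{V\oplus U}\longrightarrow S^{V'\oplus U\oplus H^+}.$$
Here $V$ and $V'$ are complex representations of $G$ on which $S^1$ acts by scalars, and $V-V'$ is the index of the Dirac operator. The circle acts trivially on the real representations $U$ and $H^+$, and $\Psi$ restricts to the inclusion on $S^U$.

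\st{1. The monopole class} Choose a non-zero point $z\in H^+$. It is fixed by $\Gamma$, and it does not lie in $\Psi(S^U)$. The equivariant Thom class of $z$ therefore pulls back to $H^*_\Gamma(S^{V\oplus U},S^U)$. The quotient $S^{V\oplus U}/S^U$ is the Thom space of $\R\oplus U$ over the unit sphere of $V$. By the Thom isomorphism, we get a class
$$\eta\in H^*_G(\PP(V))$$
of degree $2(\dim V'+d-1)=\dim_\R\PP(V)$. Its non-equivariant value on the fundamental class is $\pm\SW_X(c_1(\s))$, by \cite[Prop.~3.3]{BF}. Hence $\eta\neq0$.

\st{2. Localization} Let $V_j$ and $V'_j$ be the $\zeta^j$-eigenspaces of $\tau$, of dimensions $r_j$ and $r'_j$, so that $d_j=r_j-r'_j$. Restrict $\Psi$ to the fixed set of the element $(\zeta^{-j},\tau)\in\Gamma$. This gives an $S^1$-map
$$\Psi_j\colon S^{V_j\oplus U^G}\longrightarrow S^{V'_j\oplus U^G\oplus H^+}.$$
As in Step~1, it defines a class $\eta_j\in H^{2(r'_j+d-1)}(\PP(V_j))$.

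Restricting a Thom class to a subrepresentation multiplies it by the Euler class of the complement. The Euler class of $U/U^G$ arises in both the source and the target of $\Psi$. It is not a zero divisor in $H^*_G(\PP(V_j))$, so it cancels, and
$$\eta|_{\PP(V_j)}=\pm\,e(V'/V'_j)\,\eta_j .$$
The module $H^*_G(\PP(V))$ is free over $H^*(BG)$. By the localization theorem \cite{AP}, it injects into the equivariant cohomology of the fixed set $\coprod_j\PP(V_j)$. Thus $\eta_j\neq0$ for some $j$. For this $j$ we have $r'_j+d-1\leq r_j-1$, that is, $d_j\geq d$.

\st{3. Steenrod powers} Let $p$ be odd, and write $H^*(\PP(V_j))=\F_p[y]/(y^{r_j})$. The class $\eta_j$ is a non-zero multiple of $y^{r'_j+d-1}$, so
$$\mathcal P^1\eta_j=(r'_j+d-1)\,y^{p-1}\eta_j .$$
On the other hand, $\mathcal P^1$ multiplies the $S^1$-equivariant Thom class of $V'_j$ by $r'_jy^{p-1}$, and it commutes with suspension by trivial representations. Hence $\mathcal P^1\eta_j=r'_jy^{p-1}\eta_j$. Comparing the two formulas gives
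$$(d-1)\,y^{r'_j+d+p-2}=0 .$$
If $p$ does not divide $d-1$, then $r'_j+d+p-2\geq r_j$, that is, $d_j\leq d+p-2$.
\end{proof}

\end{document}
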